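\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\a{\mathbf{a}}
\def\b{\mathbf{b}}
\def\I{\mathcal{I}}
\def\PP{\mathcal{P}}

\title{Super-exponentially close cylinders for two maps,\\ and near every overlapping system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baker, and independently B\'ar\'any and K\"aenm\"aki, showed that the cylinders of an iterated function system on $\R$ can approach one another arbitrarily fast without overlapping exactly. Their examples use six and three maps respectively, and the case of two maps was left open. We prove that two maps suffice. More generally, for every number of maps and every super-exponential speed we determine the closure of the set of examples: a system whose attractor is not a point is a limit of examples if and only if it fails the strong separation condition. For two maps with a common ratio, arbitrary speed is ruled out by Mahler's lower bound $\exp(-Cn\log n)$ for the distance between distinct roots of polynomials of degree at most $n$ with coefficients in $\{-1,0,1\}$. Hochman asked whether this can be improved to an exponential bound. We show that it cannot: Mahler's bound is sharp up to the value of $C$.
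\end{abstract}

\section{Introduction}
Let $m\geq 2$ and $\I=\{1,\ldots,m\}$. In this paper an iterated function system, or IFS, is a tuple $\Phi=(\phi_i)_{i\in\I}$ of maps $\phi_i(x)=r_ix+t_i$ of the real line with $0<|r_i|<1$. Its attractor is the unique non-empty compact set $X$ with $X=\bigcup_{i}\phi_i(X)$, and its similarity dimension $\dim_S\Phi$ is the number $s$ with $\sum_i|r_i|^s=1$. The strong separation condition holds if the sets $\phi_i(X)$ are pairwise disjoint. In that case $\dim_HX=\dim_S\Phi$, see Hutchinson \cite{Hut}.

For a word $\a=(a_1,\ldots,a_n)\in\I^n$ write $\phi_\a=\phi_{a_1}\circ\cdots\circ\phi_{a_n}$ and $r_\a=r_{a_1}\cdots r_{a_n}$. An exact overlap is an identity $\phi_\a=\phi_\b$ for distinct words of the same length. How near $\Phi$ comes to an exact overlap at level $n$ is measured by
$$\Delta_n:=\min\left\{|\phi_\a(0)-\phi_\b(0)|:\a,\b\in\I^n,\ \a\neq\b,\ r_\a=r_\b\right\},$$
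where $\min\emptyset=\infty$. Hochman \cite{Hochman} proved that $\dim_HX=\min\{\dim_S\Phi,1\}$ unless $\Delta_n\to0$ super-exponentially, that is, unless $\Delta_n^{1/n}\to0$. He proved the corresponding statement for self-similar measures, and Shmerkin \cite{Shm} extended it to $L^q$ dimensions. The exact overlaps conjecture asserts that, for Hausdorff dimension, it is enough to assume that there are no exact overlaps. Proofs were recently given by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KK}.

Hochman \cite{HochmanICM} had asked whether super-exponential decay of $\Delta_n$ forces an exact overlap. The following theorem shows that it does not.

\begin{thm}[Baker \cite{Bak1}, B\'ar\'any and K\"aenm\"aki \cite{BarKae}]
\label{known}
For every sequence $(\epsilon_n)$ of positive numbers, some IFS without exact overlaps satisfies $\Delta_n\leq\epsilon_n$ for all $n$.
\end{thm}

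Baker's example has six maps of ratio $1/2$. Chen \cite{Chen} reduced this to four maps and allowed other algebraic ratios. In \cite{Bak2} Baker gave a general criterion for families containing two subsystems with independent parameters. The smallest examples so far are those of B\'ar\'any and K\"aenm\"aki, who used transversality to find uncountably many of the form $(\lambda x,\lambda x+t,\lambda x+1)$ with $\lambda\in(1/4,1/3)$. They state as an open problem whether super-exponential decay without exact overlaps is possible with two maps \cite[Section 2]{BarKae}.

We solve this problem, and also determine where in parameter space examples can be found. Identify an IFS with the point $p=(r_1,\ldots,r_m,t_1,\ldots,t_m)\in\R^{2m}$. Let $\PP_m$ be the open set of IFSs whose attractor is not a single point, or equivalently whose maps do not all have the same fixed point. Let $\Omega_m\subset\PP_m$ consist of those which fail the strong separation condition. Outside $\Omega_m$ the sequence $\Delta_n$ decays at most exponentially. Our main result says that, up to an arbitrarily small perturbation, there is no other obstruction.

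\begin{thm}
\label{Main theorem}
Let $m\geq2$ and let $(\epsilon_n)_{n=1}^\infty$ be any sequence of positive numbers.
\begin{enumerate}
\item For every open set $V\subset\PP_m$ meeting $\Omega_m$ there are $N\in\N$ and a Cantor set $K\subset V$ such that every IFS in $K$ has no exact overlaps and satisfies
$$\Delta_n\leq\epsilon_n\quad\textrm{for all }n\geq N.$$
Moreover, its $2m$ parameters are algebraically independent over $\Q$.
\item If $\epsilon_n^{1/n}\to0$, then $\Omega_m$ is the closure in $\PP_m$ of the set of IFSs which have no exact overlaps and satisfy $\Delta_n\leq\epsilon_n$ for all large $n$.
\end{enumerate}
\end{thm}

For two maps this covers the whole overlapping range of ratios, with any choice of signs.

\begin{cor}
\label{two maps}
Let $(\epsilon_n)$ be any sequence of positive numbers. For a dense set of pairs $(r_1,r_2)$ in the region $0<|r_1|,|r_2|<1$, $|r_1|+|r_2|\geq1$, there is $\tau>0$ such that the IFS
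$$\phi_1(x)=r_1x,\qquad\phi_2(x)=r_2x+\tau$$
has no exact overlaps and satisfies $\Delta_n\leq\epsilon_n$ for all $n\geq2$.
\end{cor}

The region cannot be enlarged, since strong separation holds when $|r_1|+|r_2|<1$. Nor can one require $r_1=r_2$. Let $\mathcal{E}_n$ be the set of roots of non-zero polynomials of degree at most $n$ with coefficients in $\{-1,0,1\}$. By a bound of Mahler \cite{Mah}, distinct elements of $\mathcal{E}_n$ are at least $\exp(-Cn\log n)$ apart for $n\geq2$, where $C$ is absolute. It follows that if the Bernoulli convolution IFS $(\lambda x,\lambda x+1)$ has no exact overlaps, then
\begin{equation}
\label{speed limit}
\Delta_n\geq\exp(-C'n\log n)\quad\textrm{for infinitely many }n,
\end{equation}
for some $C'$; see \cite[Section 2]{Varju}. So for rapidly decreasing $(\epsilon_n)$ the two ratios must differ. Then $\Delta_1=\infty$, which is why Corollary \ref{two maps} begins at $n=2$.

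Hochman \cite[Question 1.10]{Hochman} asked whether there is $s>0$ such that distinct elements of $\mathcal{E}_n$ are always more than $s^n$ apart. A positive answer would replace \eqref{speed limit} by an exponential bound. Our second theorem shows that the answer is negative, and that Mahler's bound has the correct form.

\begin{thm}
\label{root theorem}
For every non-empty open interval $J\subset(1/2,1)$ there is $c>0$ such that, for all sufficiently large $n$, there exist $\alpha,\beta\in\mathcal{E}_n\cap J$ with
$$0<|\alpha-\beta|\leq\exp(-cn\log n).$$
\end{thm}

We do not decide whether a single Bernoulli convolution IFS without exact overlaps can satisfy $\Delta_n^{1/n}\to0$; see Remark \ref{open remark}. Theorem \ref{Main theorem} and Corollary \ref{two maps} are proved in Section \ref{main section}. Theorem \ref{root theorem} is proved in Section \ref{root section}, which can be read independently.

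\section{Proof of Theorem \ref{Main theorem}}
\label{main section}
Throughout this section $m$ is fixed, and a ball is an open Euclidean ball contained in $\PP_m$. A function \emph{changes sign} on a set if it takes both a strictly positive and a strictly negative value there.

\subsection{Fixed points and sign changes}
For $\omega\in\I^\N$ let
$$\pi_\omega:=\sum_{n=1}^\infty r_{\omega_1}\cdots r_{\omega_{n-1}}t_{\omega_n}$$
be the point of $X$ coded by $\omega$, regarded as a function of $p$. The series converges locally uniformly for complex parameters with all $|r_i|<1$. Hence $\pi_\omega$ is real analytic on $(-1,1)^m\times\R^m$, and $\pi_\omega(p)$ is jointly continuous in $\omega$ and $p$. We will repeatedly use that
\begin{equation}
\label{at zero}
\pi_\omega-\pi_\eta=t_{\omega_1}-t_{\eta_1}\quad\textrm{when }r_1=\cdots=r_m=0.
\end{equation}
In particular, if $\omega_1\neq\eta_1$ then $\pi_\omega-\pi_\eta$ does not vanish identically on any ball. A point $p\in\PP_m$ lies in $\Omega_m$ exactly when $\pi_\omega(p)=\pi_\eta(p)$ for some $\omega,\eta$ with $\omega_1\neq\eta_1$. By compactness of $\I^\N$, the set $\Omega_m$ is closed in $\PP_m$.

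For a non-empty finite word $\a$, let $x_\a=\pi_{\a^\infty}$ be the fixed point of $\phi_\a$. We call a pair $(\a,\b)$ of such words \emph{admissible} if $a_1\neq b_1$, and the two vectors in $\mathbb{Z}^m$ which count the occurrences of each letter in $\a$ and in $\b$ are linearly independent. The \emph{level} of the pair is the length of $\a\b$. Define the polynomial
$$D_{\a,\b}:=\phi_{\a\b}(0)-\phi_{\b\a}(0).$$
Since $\phi_\a(x)=r_\a x+(1-r_\a)x_\a$, we have
\begin{equation}
\label{commutator}
D_{\a,\b}=(1-r_\a)(1-r_\b)(x_\a-x_\b).
\end{equation}
Thus $D_{\a,\b}$ has the same sign as $x_\a-x_\b$. For an admissible pair, the words $\a\b$ and $\b\a$ are distinct and have the same ratio. Appending a common suffix to them does not change the difference of the images of $0$. Therefore
\begin{equation}
\label{Delta bound}
\Delta_n\leq|D_{\a,\b}|\quad\textrm{whenever $n$ is at least the level of }(\a,\b).
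\end{equation}

\begin{lemma}
\label{approximation}
Suppose that $\omega_1\neq\eta_1$ and that $\pi_\omega-\pi_\eta$ changes sign on a set $A\subset\PP_m$. Then there are admissible pairs $(\a,\b)$ of arbitrarily large level such that $D_{\a,\b}$ changes sign on $A$.
\end{lemma}

\begin{proof}
Let $\a$ be $\omega_1\cdots\omega_n$ followed by $2n$ copies of the letter $1$, and let $\b$ be $\eta_1\cdots\eta_n$ followed by $2n$ copies of the letter $2$. These words have the same length and different numbers of ones, so the pair is admissible. As $n\to\infty$ we have $x_\a-x_\b\to\pi_\omega-\pi_\eta$ pointwise. Now apply \eqref{commutator} at two points of $A$ where the limit has opposite signs.
\end{proof}

The next lemma supplies the first sign change.

\begin{lemma}
\label{first sign change}
If a ball $V$ meets $\Omega_m$, then $D_{\a,\b}$ changes sign on $V$ for some admissible pair $(\a,\b)$.
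\end{lemma}

\begin{proof}
By Lemma \ref{approximation} it suffices to find $\omega,\eta$ with $\omega_1\neq\eta_1$ such that $\pi_\omega-\pi_\eta$ changes sign on $V$. Let $(r,t)\in V\cap\Omega_m$.

Suppose first that $\sum_i|r_i|<1$. Choose $\omega,\eta$ with $\omega_1\neq\eta_1$ such that $F=\pi_\omega-\pi_\eta$ vanishes at $(r,t)$. There is $t^*\in\R^m$ for which the maps with parameters $(r,t^*)$ send $[0,1]$ to pairwise disjoint subintervals of $[0,1]$. Then $F(r,t^*)\neq0$. Since $F$ is linear in the translations, $F(r,t+st^*)=sF(r,t^*)$ for all $s\in\R$. So $F$ changes sign on $V$.

Now suppose that $\sum_i|r_i|\geq1$. Then $V$ contains a point $p$ with algebraically independent coordinates and similarity dimension greater than $1$. Strong separation fails at $p$, so $\pi_\omega(p)=\pi_\eta(p)$ for some $\omega,\eta$ with $\omega_1\neq\eta_1$. By \eqref{at zero}, after exchanging $\omega$ and $\eta$ if necessary, there is $p'\in V$ with $\pi_\omega(p')>\pi_\eta(p')$. Choose $n\geq1$ so that
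\begin{equation}
\label{positive side}
\pi_{\omega'}(p')>\pi_{\eta'}(p')
\end{equation}
whenever $\omega'$ and $\eta'$ agree with $\omega$ and $\eta$, respectively, in their first $n$ letters.

Consider the IFS at $p$. Each of the two points $\min X$ and $\max X$ is the image of one of these two points under some $\phi_i$. By iterating, we see that both have eventually periodic codings. We may therefore take $\omega',\eta'$ in \eqref{positive side} to be eventually periodic, with
$$\pi_{\omega'}(p)=\min\phi_{\omega_1\cdots\omega_n}(X),\qquad\pi_{\eta'}(p)=\max\phi_{\eta_1\cdots\eta_n}(X).$$
Then $\pi_{\omega'}(p)\leq\pi_\omega(p)=\pi_\eta(p)\leq\pi_{\eta'}(p)$. The function $\pi_{\omega'}-\pi_{\eta'}$ is rational with rational coefficients, and is non-zero by \eqref{at zero}. By algebraic independence it does not vanish at $p$. It is therefore negative at $p$ and positive at $p'$.
\end{proof}

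We also need a standard fact from real algebraic geometry (compare \cite[Section 4.5]{BCR}), which we prove in the form required. A hypersurface will mean a real analytic submanifold of codimension one.

\begin{lemma}
\label{algebra}
Let $D$ be a real polynomial which changes sign on a ball $V$, and let $g$ be a non-zero real polynomial. Then there is an open set $W\subset V$ such that:
\begin{enumerate}
\item $Z:=W\cap\{D=0\}$ is a non-empty connected hypersurface;
\item $D$ changes sign on every neighbourhood of every point of $Z$;
\item $W\cap\{g=0\}$ is either empty or equal to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some irreducible real factor $f$ of $D$ of odd multiplicity $e$ changes sign on $V$. Choose affine coordinates $(y,s)\in\R^{2m-1}\times\R$ in which two points of $V$ where $f$ has opposite signs have the same $y$. Then for all $y$ in a non-empty open set there is $s$ with $(y,s)\in V$ and $f(y,s)=0$.

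Write $D=f^eD_1$ and $g=f^{e'}g_1$, where $e'\geq0$ and $f$ divides neither $D_1$ nor $g_1$. Since $f$ has positive degree in $s$, it does not divide $h:=D_1g_1\,\partial f/\partial s$. By Gauss's lemma $f$ and $h$ are coprime in $\R(y)[s]$. So there are polynomials $A_1,A_2$ such that $A_1f+A_2h$ is a non-zero polynomial in $y$ alone. Choosing $y$ outside its zero set, we find $p\in V$ with $f(p)=0$ and $h(p)\neq0$. By the implicit function theorem, $p$ has an open neighbourhood $W\subset V$ on which $h$ has no zeros and in which $\{f=0\}$ is a connected hypersurface. This $W$ has the three properties.
\end{proof}

\subsection{Crossing a hypersurface of exact overlaps}
We first describe the strategy. By \eqref{Delta bound}, being very near the hypersurface $\{D_{\a,\b}=0\}$ makes $\Delta_n$ small over a long range of $n$. If a second such hypersurface crosses the first, we can move a tiny distance along the second. This destroys the first exact overlap, but keeps $\Delta_n$ small until the level at which the second takes over. The idea of passing from one exact overlap to another in this way comes from \cite{Bak1,Bak2,BarKae}. Varj\'u \cite[Section 3]{Varju} describes it as a heuristic for general families, and points out that the existence of the crossings is what requires proof.

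We obtain crossings by working only with exact overlaps of the form $\phi_{\a\b}=\phi_{\b\a}$. Where this identity holds, $\phi_\a$ and $\phi_\b$ are dilations about one point. As their ratios vary, the images of a second point under high powers of $\phi_\a$ and of $\phi_\b$ must pass each other. Common fixed points are a known way of making the weak separation property fail; see for example \cite[Section 3.2]{AKT}.

\begin{lemma}
\label{crossing}
Let $(\a,\b)$ be admissible, and let $Z\subset\PP_m$ be a non-empty hypersurface on which $D_{\a,\b}$ vanishes. Then there are admissible pairs $(\a',\b')$ of arbitrarily large level such that $D_{\a',\b'}$ changes sign on $Z$.
\end{lemma}

\begin{proof}
On $Z$ we have $x_\a=x_\b$. At no point of $\PP_m$ are the fixed points $x_1,\ldots,x_m$ all equal. After replacing $Z$ by a small relatively open subset, we may therefore assume that $x_j-x_\a$ is non-zero and of constant sign on $Z$ for some $j\in\I$, and that each $r_i$ has constant sign on $Z$.

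We claim that
$$\theta:=\frac{\log|r_\a|}{\log|r_\b|}$$
is not constant on $Z$. Suppose that $\theta=\theta_0$ on $Z$. Keeping the signs of the $r_i$ fixed, use the coordinates $(y,t)\in(-\infty,0)^m\times\R^m$, where $y_i=\log|r_i|$. The expression $\log|r_\a|-\theta_0\log|r_\b|$ is a linear form in $y$, and it is non-zero by admissibility. Its zero set $H$ in $(-\infty,0)^m\times\R^m$ is a convex, relatively open subset of a hyperplane. The hypersurface $Z$ lies in $H$ and has the same dimension, so it is open in $H$. The analytic function $x_\a-x_\b$ vanishes on $Z$, and hence on all of $H$. But if $(y,t)\in H$, then $(sy,t')\in H$ for every $s>0$ and $t'\in\R^m$. Letting $s\to\infty$ and using \eqref{at zero} gives $t'_{a_1}=t'_{b_1}$ for every $t'\in\R^m$. This contradicts $a_1\neq b_1$, and proves the claim.

Since $\theta$ is positive, we can choose $p,p'\in Z$ and $k,l\in\N$ with $\theta(p)<l/k<\theta(p')$. Then $r_\a^{2k}-r_\b^{2l}$ has opposite signs at $p$ and $p'$. Put $\omega=\a^{2k}j^\infty$ and $\eta=\b^{2l}j^\infty$. On $Z$ both $\phi_\a$ and $\phi_\b$ fix $x_\a$, so there
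$$\pi_\omega-\pi_\eta=\phi_\a^{2k}(x_j)-\phi_\b^{2l}(x_j)=(r_\a^{2k}-r_\b^{2l})(x_j-x_\a).$$
Thus $\pi_\omega-\pi_\eta$ changes sign on $Z$. As $\omega_1\neq\eta_1$, Lemma \ref{approximation} completes the proof.
\end{proof}

The following proposition is one step of the construction. It is essential that the new pair is chosen before $\delta$.

\begin{prop}
\label{step}
Let $(\a,\b)$ be admissible, suppose that $D_{\a,\b}$ changes sign on a ball $V$, and let $g$ be a non-zero real polynomial. Then there is an admissible pair $(\a',\b')$ of larger level with the following property. For every $\delta>0$ there are two balls of radius less than $\delta$, with disjoint closures contained in $V$, on each of which
\begin{enumerate}
\item $|D_{\a,\b}|<\delta$;
\item $g$ has no zeros;
\item $D_{\a',\b'}$ changes sign.
\end{enumerate}
\end{prop}

\begin{proof}
Write $D=D_{\a,\b}$, and let $W$ and $Z$ be given by Lemma \ref{algebra}. Then $g$ has no zeros in $W\setminus Z$. By Lemma \ref{crossing} there is an admissible pair $(\a',\b')$ of larger level such that $D'=D_{\a',\b'}$ changes sign on $Z$. Since $Z$ is connected and $D'$ is analytic,
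\begin{equation}
\label{nowhere dense}
Z\cap\{D'=0\}\textrm{ has empty interior in }Z.
\end{equation}
The closures in $Z$ of the non-empty sets $Z\cap\{D'>0\}$ and $Z\cap\{D'<0\}$ therefore cover $Z$. By connectedness they have a common point $q$.

Let $\delta>0$. Since $D(q)=0$, there is a ball $V'\subset W$ centred at $q$ on which $|D|<\delta$. By the choice of $q$, the polynomial $D'$ changes sign on $V'$. Apply Lemma \ref{algebra} to $D'$ and $V'$, with $D$ in the role of $g$, to obtain $W'\subset V'$ and $Z'$. The set $W'\cap Z=W'\cap\{D=0\}$ is either empty or equal to $Z'$. In the second case it would be a non-empty open subset of $Z$ on which $D'$ vanishes, contrary to \eqref{nowhere dense}. So $W'\subset W\setminus Z$, and $g$ has no zeros in $W'$. Sufficiently small balls about two distinct points of $Z'$ now have all the required properties.
\end{proof}

\subsection{The construction}
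We now prove the first part of Theorem \ref{Main theorem}. Fix $(\epsilon_n)$ and $V$, and let $g_0,g_1,g_2,\ldots$ list the non-zero polynomials in $2m$ variables with integer coefficients. To each finite binary string $\sigma$ we will attach a ball $V_\sigma$ and an admissible pair, with level $N_\sigma$ and polynomial $D_\sigma$, such that $D_\sigma$ changes sign on $V_\sigma$.

\medskip
\noindent\textbf{Initial step.} Let $V_\emptyset\subset V$ be a ball meeting $\Omega_m$. Lemma \ref{first sign change} provides the admissible pair. Set $N=N_\emptyset$.

\medskip
\noindent\textbf{Iterative step.} Suppose that the ball and the pair have been chosen for a string $\sigma$ of length $k$. Apply Proposition \ref{step} to them with $g=g_k$. This gives a new admissible pair, of level $N'>N_\sigma$, which we attach to both $\sigma0$ and $\sigma1$. Now put
$$\delta=\min\Big\{2^{-k},\min_{N_\sigma\leq n\leq N'}\epsilon_n\Big\},$$
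and let $V_{\sigma0},V_{\sigma1}$ be the two balls that the proposition gives for this $\delta$. The new polynomial changes sign on each, so the process can continue. By \eqref{Delta bound}, on $V_{\sigma0}\cup V_{\sigma1}$ we have
\begin{equation}
\label{outcome}
g_k\neq0\qquad\textrm{and}\qquad\Delta_n\leq|D_\sigma|<\epsilon_n\quad\textrm{for }N_\sigma\leq n\leq N'.
\end{equation}

The closures of $V_{\sigma0}$ and $V_{\sigma1}$ are disjoint subsets of $V_\sigma$, and the radii tend to zero. Hence
$$K:=\bigcap_{k=0}^\infty\ \bigcup_{\sigma\in\{0,1\}^k}V_\sigma$$
is a Cantor set in $V$. Along any infinite binary sequence the levels increase strictly, so the ranges of $n$ in \eqref{outcome} cover all integers $n\geq N$. Thus every point of $K$ satisfies $\Delta_n\leq\epsilon_n$ for all $n\geq N$.

\medskip
\noindent\textbf{No exact overlaps.} Let $p\in K$. By \eqref{outcome} no $g_k$ vanishes at $p$, so the coordinates of $p$ are algebraically independent. Suppose that $\phi_\a=\phi_\b$ at $p$ for distinct words of the same length. After cancelling their common prefix we may assume that $a_1\neq b_1$. Then $\phi_\a(0)-\phi_\b(0)$ is an integer polynomial in the parameters which vanishes at $p$. It is not the zero polynomial, because it equals $t_{a_1}-t_{b_1}$ when all $r_i$ are zero. This contradiction proves the first part of the theorem.

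\medskip
\noindent\textbf{The closure.} Suppose that strong separation holds, and let $\gamma>0$ be the least distance between two of the sets $\phi_i(X)$. If $\a,\b\in\I^n$ are distinct and $r_\a=r_\b$, then $\phi_\a-\phi_\b$ is constant. Evaluating it at a point of $X$ and factoring out the common prefix gives
$$\Delta_n\geq\gamma\,\big(\min_i|r_i|\big)^{n}.$$
So if $\epsilon_n^{1/n}\to0$, every IFS in $\PP_m$ with $\Delta_n\leq\epsilon_n$ for all large $n$ lies in the closed set $\Omega_m$. Together with the first part, this proves the second part of Theorem \ref{Main theorem}. \qed

\begin{proof}[Proof of Corollary \ref{two maps}]
Pairs with $|r_1|+|r_2|>1$ are dense in the given region. For such a pair the IFS $(r_1x,r_2x+1)$ has similarity dimension greater than $1$, so it belongs to $\Omega_2$. By Theorem \ref{Main theorem} there is an arbitrarily close IFS in $\PP_2$ with no exact overlaps and with $\Delta_n\leq\epsilon_n$ for all $n\geq N$, for some $N$.

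Conjugation by $x\mapsto cx+e$ preserves the ratios and the absence of exact overlaps, and multiplies each $\Delta_n$ by $|c|$. We use it to move the fixed point of $\phi_1$ to $0$ and to make $\tau=\phi_2(0)$ positive, with $|c|$ as small as we wish. Since the words $12$ and $21$ have the same ratio, $\Delta_n$ is finite for $n\geq2$. For small $|c|$ the bound therefore holds for $2\leq n<N$ as well.
\end{proof}

\begin{remark}
For three maps there are examples of arbitrarily small similarity dimension: apply Theorem \ref{Main theorem} near $(rx,rx,rx+1)$ with $r$ small. Moreover, the examples in Theorem \ref{Main theorem} satisfy $\dim_HX=\min\{\dim_S\Phi,1\}$, since by \cite{KK,OpenAI} this holds for every IFS without exact overlaps.
\end{remark}

\section{Proof of Theorem \ref{root theorem}}
\label{root section}
If a fixed polynomial $U$ is exponentially small in $n$ at a root of a polynomial $P$ of degree $n$, then $U^k$ has size $\exp(-cnk)$ there. Taking powers of a small quantity is a familiar source of close roots, as in Mignotte's polynomials $x^n-2(ax-1)^2$ \cite{Mig}. The difficulty is that $U^k$ has large coefficients. We will choose $P$ so that one of its multiples consists of a shifted copy of $-U^k$, together with terms whose exponents are all different. Adding back the shifted copy of $U^k$ then leaves a polynomial with coefficients in $\{-1,0,1\}$. There is room to do this with $k$ of order $\log n$.

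\subsection{The polynomials}
Pick $\gamma\in J$ and let $1=\sum_{i\geq1}e_i\gamma^i$ be the greedy expansion of $1$. As $1/2<\gamma<1$, we have $e_i\in\{0,1\}$ and $e_1=1$. Put
$$U(x)=1-\sum_{i=1}^de_ix^i.$$
Then $U'\leq-1$ on $[0,\infty)$, and $U(\gamma)\to0$ as $d\to\infty$. We can therefore fix $d$ so that the positive root $\lambda$ of $U$ lies in $J$. Fix also $\rho\in J$ with $\rho>\lambda$, and let $\ell\geq2$ be the number of terms of $U$. From now on $n$ is large in terms of these choices. Set
$$k=\left\lfloor\frac{\log n}{4\log\ell}\right\rfloor,\quad M=\ell^k,\quad L=(k+1)d+1,\quad E=3LM^3,\quad N=n-2E.$$
We have $M\leq n^{1/4}$ and $E=O(n^{3/4}\log n)$. Thus $N=n-o(n)$, and we may assume that $N>E$ and $k\geq2$.

Multiplying out without collecting terms gives
$$U(x)^k=\sum_{i=1}^M\sigma_ix^{h_i},\qquad\sigma_i\in\{-1,1\},\quad0\leq h_i\leq kd.$$
For $1\leq i\leq M$ let
$$b_i=L(i+2Mi^2),$$
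so that $L\leq b_i\leq E$. These numbers form a Sidon set, of the quadratic kind used by Erd\H{o}s and Tur\'an \cite{ET}: the differences $b_j-b_i$ with $i\neq j$ are pairwise distinct. Indeed,
$$(b_j-b_i)/L=(j-i)\big(1+2M(i+j)\big).$$
The residue of this number modulo $2M$ determines $j-i$, and then the number itself determines $i+j$. Define
$$B(x)=\sum_{j=1}^Mx^{b_j},\qquad S(x)=\sum_{i=1}^M\sigma_ix^{h_i+E-b_i},\qquad R(x)=\sum_{i\neq j}\sigma_ix^{h_i+E+b_j-b_i},$$
and finally
$$P=U-x^NB,\qquad Q=SU-x^NR.$$

\begin{lemma}
\label{polynomials}
The polynomials $P$ and $Q$ are non-zero, have degree at most $n$, and have coefficients in $\{-1,0,1\}$. They satisfy
\begin{equation}
\label{identity}
Q=SP+x^{N+E}U^k.
\end{equation}
Moreover, if $n$ is large then $|S(x)|\geq x^E/2$ for $0<x\leq\rho$.
\end{lemma}

\begin{proof}
The assertions about $P$ hold because the $b_j$ are distinct and at most $E$, and $N>d$.

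The product $SU$ is the sum over $i$ of $x^{E-b_i}\cdot\sigma_ix^{h_i}U(x)$. Each $\sigma_ix^{h_i}U(x)$ has coefficients in $\{-1,0,1\}$ and degree less than $L$. The numbers $E-b_i$ are distinct multiples of $L$ in $[0,E-L]$. So no two summands share an exponent, and $SU$ is non-zero, with coefficients in $\{-1,0,1\}$ and degree less than $E$. Similarly, the numbers $E+b_j-b_i$ with $i\neq j$ are distinct multiples of $L$ in $[0,2E-L]$, and $0\leq h_i<L$. So $R$ has coefficients in $\{-1,0,1\}$ and degree less than $2E$. Since $N>E$ and $N+2E=n$, the assertions about $Q$ follow.

Separating the terms with $i=j$ in the product $SB$ gives $SB=x^EU^k+R$. This implies \eqref{identity}.

The exponents in $S$ are at most $E$, and any two of them differ by at least $2ML-L\geq M$. Comparing the term of lowest degree with the others, for $0<x\leq\rho$ and large $n$ we obtain
$$|S(x)|\geq x^E\Big(1-\frac{\rho^M}{1-\rho^M}\Big)\geq\frac{x^E}{2}.\qedhere$$
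\end{proof}

\subsection{Their roots}
Put $\kappa=\rho^{n/2}$. For large $n$ we have $M\rho^N\leq\kappa/2$. Since $B$ has non-negative coefficients,
\begin{equation}
\label{slope}
P'\leq U'\leq-1\quad\textrm{on }[0,1].
\end{equation}
Also $P(0)=1$ and $P(\lambda)=-\lambda^NB(\lambda)\in[-\kappa/2,0)$. Hence $P$ has a root $\alpha$ with $\lambda-\kappa/2\leq\alpha<\lambda$, and
\begin{equation}
\label{U small}
0<U(\alpha)=\alpha^NB(\alpha)\leq\kappa/2.
\end{equation}

For large $n$ the interval $I=[\alpha-\kappa^k,\alpha+\kappa^k]$ lies in $J\cap(0,\rho]$. Since $|U'|\leq d^2$ on $[0,1]$ and $k\geq2$, it follows from \eqref{U small} that $|U|\leq\kappa/2+d^2\kappa^k\leq\kappa$ on $I$. By Lemma \ref{polynomials}, for $x\in I$ we have $S(x)\neq0$ and
$$\left|\frac{Q(x)}{S(x)}-P(x)\right|=\frac{x^{N+E}|U(x)|^k}{|S(x)|}\leq2\rho^N\kappa^k<\kappa^k.$$
On the other hand, \eqref{slope} gives $P(\alpha-\kappa^k)\geq\kappa^k$ and $P(\alpha+\kappa^k)\leq-\kappa^k$. So $Q/S$ has opposite signs at the endpoints of $I$, and $Q$ has a root $\beta\in I$. By \eqref{identity} and \eqref{U small},
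$$Q(\alpha)=\alpha^{N+E}U(\alpha)^k\neq0,$$
so $\beta\neq\alpha$. Thus $\alpha$ and $\beta$ are distinct elements of $\mathcal{E}_n\cap J$. Finally $k\geq\log n/(8\log\ell)$, and therefore
$$|\alpha-\beta|\leq\rho^{nk/2}\leq\exp(-cn\log n),\qquad\textrm{where }c=\frac{\log(1/\rho)}{16\log\ell}.$$
This proves Theorem \ref{root theorem}. \qed

\begin{remark}
\label{open remark}
Theorem \ref{root theorem} shows that an exponential version of \eqref{speed limit} cannot be deduced from a uniform separation bound for $\mathcal{E}_n$. It does not show that such a version is false. A counterexample would require an infinite chain of roots of increasing degrees, each super-exponentially close to the next in terms of the larger degree. Our argument produces close pairs in every large degree, but we have not been able to join them into such a chain.
\end{remark}

\end{document}
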